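\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\p}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title[Weyl's conjecture for smooth domains]{Weyl's conjecture for smooth domains without circular algebraic pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\geq 2$, be a bounded domain with smooth boundary. Call a boundary point circular if $\p\Omega$ has contact of infinite order there with an algebraic hypersurface whose leading form is divisible by $|x|^2$. We prove that if the circular points form a null set, then so do the periodic billiard trajectories. The conjectures of Ivrii and Weyl therefore hold for $\Omega$. This covers every domain with real-analytic boundary, convex or not, unless a boundary component lies in one of these special algebraic hypersurfaces.

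The main step needs no hypothesis on the boundary. It shows that in a trajectory which is periodic to infinite order, the reflections in non-algebraic mirrors can be cancelled in pairs without changing the length.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded open set with $C^\infty$ boundary. Denote its Dirichlet and Neumann eigenvalues by $\lambda_k(\Omega)$ and $\mu_k(\Omega)$, and their counting functions by $N^{\mathcal D}$ and $N^{\mathcal N}$. Weyl conjectured in 1913 that, as $\lambda\to\infty$,
\begin{equation}\label{weyl}
N^{\mathcal D/\mathcal N}(\lambda,\Omega)=\frac{\omega_n|\Omega|}{(2\pi)^n}\lambda^{n/2}\mp\frac{\omega_{n-1}|\p\Omega|}{4(2\pi)^{n-1}}\lambda^{(n-1)/2}+o(\lambda^{(n-1)/2}),
\end{equation}
where $\omega_n$ is the volume of the unit ball in $\R^n$.

\subsection{Two-term asymptotics and shape optimisation}
Formula \eqref{weyl} predicts that, at fixed volume, a smaller perimeter gives smaller high Dirichlet eigenvalues and larger high Neumann eigenvalues. This prediction underlies the asymptotic shape optimisation initiated by Antunes and Freitas~\cite{AF}. Gittins and Larson~\cite{GL} proved that optimal cuboids converge to the cube in every dimension. For cuboids \eqref{weyl} comes from counting lattice points. For a general smooth domain it is not known, even when the domain is kept fixed.

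\subsection{Periodic trajectories}
Ivrii~\cite{Iv} (see also~\cite{Iv2,SV}) proved that \eqref{weyl} holds whenever the periodic billiard trajectories of $\Omega$ form a null set in phase space. He conjectured that they always do.

The conjecture is known for convex domains with analytic boundary (Vassiliev~\cite{Va}), for a residual set of smooth domains (Petkov and Stojanov~\cite{PS}), and for very general algebraic plane curves (Weinreich~\cite{We}). For arbitrary domains, trajectories of period three were treated by Rychlik~\cite{Ry} and Vorobets~\cite{Vo}, and planar trajectories of period four by Glutsyuk and Kudryashov~\cite{GK}. The result closest to ours is due to Glutsyuk~\cite{Gl}. He treated all odd periods in the plane when the mirrors are algebraic curves which avoid the two circular points at infinity.

Some caution is suggested by the work of Callis~\cite{Ca}, who showed that the return map of a convex planar billiard can agree with the identity to any prescribed finite order. Moreover, the analogue of the conjecture for projective billiards is false~\cite{Fi,Go}.

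\subsection{Main results}
Let $\Gamma\subset\R^n$ be an embedded $C^\infty$ hypersurface.

\begin{definition}
A point of $\Gamma$ is \emph{algebraic} if there is a non-zero real polynomial $G$ such that $G|_\Gamma$ vanishes to infinite order at that point. One can then take $G$ irreducible, which determines it up to a constant factor; we call it the \emph{osculating polynomial}. The point is \emph{circular} if the homogeneous part of top degree of the osculating polynomial is divisible by $|x|^2$.
\end{definition}

The points of a sphere or of a torus of revolution are circular. A generic algebraic hypersurface of given degree has no circular points. A connected analytic hypersurface which lies in no algebraic one has no algebraic points at all.

\begin{theorem}\label{T1}
Let $n\geq2$ and let $\Omega\subset\R^n$ be bounded and open with $C^\infty$ boundary. Suppose that the circular points of $\p\Omega$ have surface measure zero. Then the periodic billiard trajectories of $\Omega$ form a null set, and \eqref{weyl} holds for both boundary conditions.
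\end{theorem}

Theorem~\ref{T1} follows from a statement about a single trajectory. Consider a closed billiard trajectory with $q$ transversal reflections in $\Gamma$. Let $z^0=(x^0,\xi^0)$ be the position and velocity at an interior point of one of its sides. A particle starting at $z=(x,\xi)$ near $z^0$ moves, after $m$ reflections, according to $t\mapsto x_m(z)+t\xi_m(z)$. The trajectory is \emph{absolutely periodic} if
\begin{equation}\label{Phi}
\Phi(z)=\bigl(\xi_q(z)-\xi,\ (x_q(z)-x)\wedge\xi\bigr)
\end{equation}
vanishes to infinite order at $z^0$. Safarov and Vassiliev~\cite{SV} conjectured that this never happens.

\begin{theorem}\label{T2}
Every absolutely periodic trajectory has a vertex at a circular point.
\end{theorem}

The main ingredient is the following unconditional reduction. Complex reflections and their signed total length are given by the formulae \eqref{refl} and \eqref{closed} below.

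\begin{theorem}\label{T3}
Suppose that $\Gamma$ has an absolutely periodic trajectory of length $L$. Then a non-empty open set of complex rays closes up, with signed length $L$, after at most $q$ reflections in complex hypersurfaces $\{G=0\}$. Each such $G$ is the osculating polynomial at an algebraic vertex of the given trajectory.
\end{theorem}

For shape optimisation we obtain the comparison which \eqref{weyl} predicts.

\begin{corollary}\label{C1}
Let $\Omega$ be as in Theorem~\ref{T1} and let $B$ be a ball of the same volume. There is a $c>0$ such that, for all large $k$,
\[
\lambda_k(\Omega)\geq\lambda_k(B)+ck^{1/n},\qquad \mu_k(\Omega)\leq\mu_k(B)-ck^{1/n}.
\]
\end{corollary}

\subsection{Strategy of proof}
The law of reflection is rational in the velocity $\xi$, while the length of a trajectory is its duration $T$ times $\sqrt{\xi\cdot\xi}$. In a periodic family the length is a non-zero constant, so $\xi\cdot\xi$ must be a square in the field generated by the vertices. For non-circular algebraic mirrors we exclude this by following complex rays with $\xi\cdot\xi=0$.

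A general smooth mirror gives only a formal power series, which cannot be continued to such rays. We remove these mirrors instead. The tangent lines of a non-algebraic mirror are Zariski dense among all lines, so a ray can be made to graze it while remaining algebraically generic. A periodic family forces an algebraic relation between the jets of the mirrors. Using the square-root singularity at grazing, we show that the two ends of a shortest relation have a non-constant function in common. The Hamiltonian flow of this function identifies the two reflections, and they cancel.

\subsection{Additional remarks}
We do not prove Ivrii's conjecture in full. The case left open is that of circular algebraic mirrors, which by Theorem~\ref{T3} is a question about algebraic functions only. Nor do we treat domains depending on $k$.

Several ideas are borrowed. Isotropic complex rays were brought to this problem by Glutsyuk~\cite{Gl}, and degenerate trajectories are central in~\cite{GK}. The fold at grazing rays is classical, see Melrose~\cite{Me}. We use K\"ahler differentials in the manner of Ax~\cite{Ax}. Lemma~\ref{common} is a form of the chain construction of Campana~\cite{Cam}. The use of independent pairs of solutions in Lemma~\ref{fold} is related to~\cite{FJM}.

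Section~\ref{prelim} sets up the algebraic framework. In Section~\ref{cancel} we cancel the non-algebraic mirrors, and in Section~\ref{proofs} we deduce the theorems. A lemma on Puiseux expansions is proved in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Differential fields}
Let $\K\supset\C$ be an algebraically closed field with $2n$ commuting, linearly independent derivations over $\C$. Let $\D$ be their $\K$-span and $\kk$ their field of constants. A $2n$-tuple $u$ is a \emph{coordinate system} if no non-zero $D\in\D$ kills it. It then defines commuting derivations $\p/\p u_a\in\D$. A subfield containing $\kk$ and a coordinate system $u$ is \emph{stable} if the $\p/\p u_a$ preserve it; this does not depend on the choice of $u$ in the subfield. A bar denotes algebraic closure, and the dot product is bilinear.

We use three standard facts in characteristic zero (see~\cite{Ko}).
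\begin{itemize}
\item Derivations extend uniquely to algebraic extensions.
\item Elements are algebraically independent over $\kk$ if and only if their K\"ahler differentials over $\kk$ are linearly independent.
\item If a subfield $F$ is preserved by a set of derivations with field of constants $C$, then $F$ and $C$ are linearly disjoint over $F\cap C$.
\end{itemize}
We shall sometimes enlarge $\K$. If $\kk'$ is the new field of constants, we then replace each subfield $F$ by $\kk'F$ and rename $\kk'$ as $\kk$. By the third fact this affects neither algebraic dependence over the constants nor linear dependence of differentials.

\subsection{Rays and mirrors}
A \emph{ray} is a coordinate system $z=(x,\xi)\in\K^n\times\K^n$; we write $E=\xi\cdot\xi$. A \emph{mirror point} on $z$ is a point $y=x+\tau\xi$, $\tau\in\K$, for which there is a $\nu\in\K^n$ with
\[
\nu\cdot\nu\neq0,\qquad \nu\cdot Dy=0\quad\text{for all }D\in\D.
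\]
After relabelling the axes we take $\nu_n=1$. The indices $b,c$ run from $1$ to $n-1$, and $y'=(y_b)$. With $w=\nu\cdot\xi$ we have
\begin{equation}\label{Dtau}
wD\tau=-\nu\cdot(Dx+\tau D\xi).
\end{equation}
Hence $w\neq0$. A derivation killing $y',\tau,\xi$ kills $y_n$ and $x$, so $(y',\tau,\xi)$ is a coordinate system. Write $\p_b=\p/\p y_b$, so that $\nu_b=-\p_by_n$.

A \emph{mirror field} of $y$ is a field $K\supset\kk(y)$ which is preserved by the $\p_b$ and satisfies
\[
Da=\sum_b\p_ba\,Dy_b\qquad(a\in K,\ D\in\D).
\]
The smallest one is generated by $y'$ and all derivatives of $y_n$. Algebraic extensions of mirror fields are mirror fields. The field $K(z)=K(\tau,\xi)$ is stable, and $\tau,\xi$ are algebraically independent over $K$.

We call $y$ \emph{transcendental} if $y_1,\dots,y_n$ are algebraically independent over $\kk$, and \emph{algebraic} otherwise. In the latter case $y$ is a generic point of an irreducible hypersurface $\{G=0\}$ and $\nu$ is parallel to $\nabla G(y)$. We then always take $K=\kk(y)$.

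The \emph{reflection} of $z$ at $y$ is $z^+=(x^+,\xi^+)$, where
\begin{equation}\label{refl}
\xi^+=\xi-\rho\nu,\qquad x^+=y-\tau\xi^+,\qquad \rho=\frac{2w}{\nu\cdot\nu}.
\end{equation}
If $Dz^+=0$, then $Dy=\xi^+D\tau$, so $D\tau=0$, $Dy=0$, $D\nu=0$ and $D=0$. Thus $z^+$ is a ray. It has $y$ as a mirror point with the same mirror fields, and its reflection at $y$ is $z$.

A \emph{path} is a sequence of rays $z_0,\dots,z_q$ in which each $z_m$ is the reflection of $z_{m-1}$ at a mirror point. We label the objects belonging to that point by $m$. The path is \emph{closed, of signed length} $L\in\C\setminus\{0\}$, if for some $T\in\K$
\begin{equation}\label{closed}
z_q=(x_0-T\xi_0,\ \xi_0),\qquad T^2E=L^2.
\end{equation}

\subsection{Contact forms}
Let $d$ be the K\"ahler differential over $\kk$. A $1$-form is a \emph{contact form} if it annihilates $\D$. For a subfield $F$, let $I(F)$ be the space of contact forms in the $\K$-span $\K\,dF$ of the $da$, $a\in F$. If $F$ is stable and contains the ray $z$, then $\K\,dF=\K\,dz\oplus I(F)$.

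For a mirror field $K$ the space $I(K)=I(K(z))$ is spanned by the forms
\[
\gamma(a)=da-\sum_b\p_ba\,dy_b,\qquad a\in K.
\]
It contains $\beta=\gamma(y_n)=\nu\cdot dy$. If $y$ is transcendental then $\beta\neq0$, and if $y$ is algebraic then $I(K)=0$. For a stable field $M$ containing $z$, the fields $K(z)$ and $M$ are algebraically independent over $\kk(z)$ if and only if $I(K)\cap I(M)=0$.

Let $\nabla_D$ be the Lie derivative along $D\in\D$. On contact forms $\nabla_D\eta=d\eta(D,\cdot)$, and therefore
\begin{equation}\label{lie}
\nabla_D\gamma(a)=\sum_bDy_b\,\gamma(\p_ba).
\end{equation}

Along a path choose mirror fields $K_m$ and put $I_m=I(K_m)$. By induction on $j$, the field $\kk(z_{i-1})K_i\cdots K_j$ is stable, contains $z_{i-1},\dots,z_j$, and has contact forms $I_i+\dots+I_j$. Finally let $\alpha=\xi\cdot dx$. Substituting $x=y-\tau\xi$ gives
\begin{equation}\label{alpha}
\alpha=\xi\cdot dy-E\,d\tau-\tfrac12\tau\,dE,\qquad\text{whence}\qquad \alpha_{m}=\alpha_{m-1}-\rho_m\beta_m.
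\end{equation}
In particular the restriction of $d\alpha_m$ to $\D\times\D$ does not depend on $m$.

\subsection{The fold at grazing rays}
Consider a discretely valued field with valuation ring $\OO$ and uniformiser $w$. We call a derivation $D$ \emph{moderate} if $wD(\OO)\subset\OO$, and \emph{transversal} if in addition $wDw$ is a unit. Moderate derivations extend continuously to the completion. A transversal derivation lowers every non-zero valuation by exactly $2$, so its non-zero constants are units. Lemma~\ref{puiseux} attaches an involution to a transversal derivation $P$ and an element $\theta\in\OO$ with $P\theta=1$.

Let $y$ be a transcendental mirror point on $z$, with mirror field $K$. Let $M$ be a stable field containing $z$ with $I(K)\cap I(M)=0$. The linear form $w=\nu\cdot\xi$ defines a valuation of $K(z)=K(\tau,\xi)$ which is trivial on $K$. Let $\kappa$ be its residue field. A \emph{fold valuation} for $(K,M)$ is an extension of this valuation to $MK$ which is trivial on $M$, and for which $M$ and $\kappa$ are algebraically independent over $\kk(z)$ in the residue field.

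\begin{lemma}\label{fold}
Fold valuations exist, and each has the following properties.
\begin{enumerate}
\item[(a)] The element $w$ is a uniformiser, and $\OO$ is a localisation of the ring generated by $M,K,\tau,\xi$.
\item[(b)] Every $D\in\D$ with $Dz\in M^{2n}$ is moderate. It is transversal if and only if $\nu\cdot(Dx+\tau D\xi)$ is a unit.
\item[(c)] The completion has a continuous involution $\sigma$ which is trivial on $M$ and on the residue field, and commutes with these $D$. If $u$ is a coordinate system in $M$ and $\p/\p u_a$ is transversal, then $\sigma$ is the involution attached to $\p/\p u_a$ and $u_a$.
\item[(d)] Every element of $MK$ fixed by $\sigma$ is algebraic over $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\kappa=K(\tau,\xi_1,\dots,\xi_{n-1})$, with $\xi_n=-\sum\nu_b\xi_b$. Since $y$ is transcendental, $\nu$ is not constant. So $h=\sum\p_b\nu_c\,\xi_b\xi_c$ is non-zero in $\kappa$.

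We first show that the valuation is trivial on $\kk(z)$. It suffices to show that $dx,d\xi$ are linearly independent as differentials of $\kappa$. A relation $A\cdot dx+B\cdot d\xi=0$ reads
\[
A\cdot dy-(A\cdot\xi)\,d\tau+(B-\tau A)\cdot d\xi=0.
\]
Evaluating on $\p/\p\tau$ gives $A\cdot\xi=0$. Evaluating on the $\p/\p\xi_b$ gives $B-\tau A=\mu\nu$ for some $\mu$. The derivation $\sum\xi_b\p_b$ then gives $\mu h=0$, so $\mu=0$. Now the $\p_b$ give $A=A_n\nu$, and the relation becomes $A_n\beta=0$. Hence $A=B=0$.

Let $S$ be a transcendence basis of $M$ over $\kk(z)$. The fold valuations are precisely the extensions to $MK$ of the Gauss valuation of $K(z)(S)$. The remaining extension is obtained by adjoining elements which are separable over the trivially valued field $\kk(z)(S)$. It is therefore unramified, and (a) follows.

By (a) and \eqref{Dtau}, the derivations in (b) are moderate. Moreover $Dw=D\nu\cdot\xi+\nu\cdot D\xi$ and $Dy=Dx+\tau D\xi+\xi D\tau$, so
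\begin{equation}\label{wDw}
wDw\equiv-h\,\nu\cdot(Dx+\tau D\xi)\pmod w.
\end{equation}
This proves (b).

In particular $P=\p/\p x_n$ is transversal. Let $\sigma$ be the involution attached to $P$ and $x_n$. If $g\in M$, then all $P^mg$ lie in $\OO$. So the expansion of $g$ in Lemma~\ref{puiseux} has only integer exponents, and $\sigma g=g$. By the same lemma $\sigma$ commutes with the $\p/\p z_a$, hence with the derivations in (b). If $\p/\p u_a$ is transversal and kills $g$, then $g-\sigma g$ is a constant of positive valuation and so vanishes. Thus $\sigma$ is a non-trivial involution fixing $u_a$ and the constants of $\p/\p u_a$. This proves (c).

For (d), write $y^*=\sigma y$, $\tau^*=\sigma\tau$ and $K^*=\sigma K$. We have $\tau^*\neq\tau$, since $P\tau=-1/w$. Hence $\xi=(y^*-y)/(\tau^*-\tau)$, and
\begin{equation}\label{pair}
\kk(y,y^*,\tau,\tau^*)=\kk(z,\tau,\tau^*).
\end{equation}
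It follows that $(y',{y^*}',\tau,\tau^*)$ is a coordinate system of the completion. In these coordinates the $\p/\p y_b$ preserve $K$, have constants $\kk$ there, and kill $K^*$. So $K$ and $K^*$ are linearly disjoint over $\kk$. The derivations $\p/\p\tau$, $\p/\p\tau^*$ show that $\tau,\tau^*$ are algebraically independent over $KK^*$.

Let $S'$ be a transcendence basis of $K$ over $\kk(y)$. By \eqref{pair}, the elements $z,\tau,S',\tau^*,\sigma S'$ are algebraically independent over $\kk$. Thus $K(z)$ and $K^*(z)$ are algebraically independent over $\kk(z)$.

Both fields lie in the closure $\widehat{K(z)}$ of $K(z)$, because Lemma~\ref{puiseux} also applies to $K(z)$, $P$ and $x_n$. Elements of $M$ which are algebraically independent over $\kk(z)$ remain so over $\kappa$, and hence over $\widehat{K(z)}$. Consequently $MK$ and $MK^*$ are algebraically independent over $M$. An element of $MK$ fixed by $\sigma$ lies in both, and (d) follows.
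\end{proof}

\section{Cancellation of transcendental mirrors}\label{cancel}

This section is devoted to the following result.

\begin{proposition}\label{main}
Suppose that a closed path with $q$ reflections has a transcendental mirror point. Then, in an extension of $\K$, its endpoints are joined by a path with $q-2$ reflections. Every algebraic mirror point of the new path lies on the hypersurface of an algebraic mirror point of the old one.
\end{proposition}

By \eqref{closed} we have $\alpha_q-\alpha_0=-d(T^2E)/(2T)=0$. So \eqref{alpha} gives $\sum\rho_m\beta_m=0$, and the sum $I_1+\dots+I_q$ is not direct.

Among all extensions of $\K$ and all choices of mirror fields, choose $i<j$ such that $I_i+\dots+I_j$ is not direct and $j-i$ is as small as possible. Then the $i$th and $j$th mirror points are transcendental, and
\begin{equation}\label{minimal}
\text{all sums over shorter intervals are direct, for every choice of mirror fields.}
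\end{equation}
Put $M=\kk(z_i)K_{i+1}\cdots K_{j-1}$. Throughout this section $z=z_i$ and $\tilde z=z_{j-1}$; both rays lie in $M$. The symbols $y,\nu,\tau,w$ refer to the $i$th mirror point, regarded as a point on $z$.

\subsection{The two ends determine each other}

\begin{lemma}\label{algebraic}
We may take for $K_i$ and $K_j$ the smallest mirror fields, and then $\overline{MK_i}=\overline{MK_j}$.
\end{lemma}

\begin{proof}
Let $F=MK_i$, with a fold valuation and completion $\widehat F$. Suppose that $\tau_j$ is transcendental over $F$. Give $\widehat F(\tau_j)$ the Gauss valuation, and let $\sigma$ fix $\tau_j$. The derivations
\[
P_a=\frac{\p}{\p\tilde\xi_a}-\tau_j\frac{\p}{\p\tilde x_a}\in\D
\]
rotate $\tilde z$ about the $j$th mirror point. They kill $K_j$ and $\tau_j$, preserve $F(\tau_j)$, and extend to moderate derivations of $\widehat F(\tau_j)$ commuting with $\sigma$.

The derivation $\p/\p x_n$ is transversal and is an $M$-combination of the $\p/\p\tilde z_a$. So one of the latter is transversal. Since the residue of $\tau_j$ is transcendental, some $P=P_a$ is then transversal as well.

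Let $C$ be the field of constants of $P$ in $F(\tau_j)$. For $g\in C$, the constant $g-\sigma g$ has positive valuation, so it is zero. Write $g$ as a rational function of $\tau_j$ in lowest terms with monic denominator. Its coefficients are fixed by $\sigma$. By Lemma~\ref{fold}(d), $C$ is therefore algebraic over $M(\tau_j)$.

Now $F(\tau_j)$ is linearly disjoint over $C$ from the constants of $P$, which contain $K_j$. Hence $F(\tau_j)$ and $MK_j$ are algebraically independent over $M(\tau_j)$. As $\tau_j$ is transcendental over $F$, the fields $F$ and $MK_j$ are algebraically independent over $M$. Together with \eqref{minimal} this makes $I_i+\dots+I_j$ direct, a contradiction.

So the stable field $\overline F$ contains $\tau_j$, and with it the smallest mirror field of the $j$th point. Replace $K_j$ by that field. Then $0\neq I_j\subset I(F)$, so the sum is still not direct. Apply the same argument to the reversed path, replacing $K_i$, and then once more to the original path.
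\end{proof}

\subsection{The intermediate mirrors do not take part}

\begin{lemma}\label{nomix}
With this choice of mirror fields, $I_i=I_j$.
\end{lemma}

\begin{proof}
By \eqref{lie}, $I_i$ is generated by $\beta_i$ under the $\nabla_D$, and these preserve $I_j$. By symmetry it is thus enough to show that $\beta_i\in I_j$. Let $F=MK_iK_j$. By Lemma~\ref{algebraic} and \eqref{minimal},
\[
I(F)=I_{i+1}\oplus\dots\oplus I_j.
\]
Suppose that $\beta_i$ has a non-zero component in $I_e$, where $i<e<j$.

\smallskip\noindent\emph{Step 1: a deformation of the $e$th mirror.}
The Lie derivatives extend the basic derivations of $\K$ to commuting derivations of the symmetric algebra of $I_e$. Replace $\K$ by the algebraic closure of the fraction field of this algebra. The inclusion of $I_e$ then gives a linear functional $\varphi$ on $I_e$, which we extend by zero on the other summands of $I(F)$. It satisfies
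\[
\varphi(\nabla_D\eta)=D\varphi(\eta),\qquad f:=\varphi(\beta_i)\neq0.
\]
Let $\delta\colon F\to\K$ be the derivation which, as a functional on $\K\,dF$, vanishes on $d\tilde z$ and equals $\varphi$ on $I(F)$. It commutes with the $\p/\p\tilde z_a$ and kills $K_j(\tilde z)$. In particular $\delta\tau_j=0$.

For $i\leq m<j$ let $K_m'$ be generated over $K_m$ by the $\varphi(\gamma(a))$, $a\in K_m$. By \eqref{lie} these are mirror fields, so \eqref{minimal} applies to them. Put $M'=\kk(z)K'_{i+1}\cdots K'_{j-1}$. Then $\delta(M)\subset M'$ and $f\in K_i'$.

By \eqref{alpha}, $\alpha_i=\alpha_{j-1}+\eta$ with $\eta=\sum_{i<m<j}\rho_m\beta_m$. Set
\[
u=\varphi(\eta)=\rho_e\varphi(\beta_e)\in M'.
\]
Since $\delta\tilde z=0$, we get $d\alpha_i(D,\delta)=\varphi(\nabla_D\eta)=Du$ for all $D\in\D$. This means that
\begin{equation}\label{hamilton}
\delta x=\p u/\p\xi,\qquad \delta\xi=-\p u/\p x.
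\end{equation}

\smallskip\noindent\emph{Step 2: grazing the $i$th mirror.}
Take a fold valuation for $(K_i',M')$, with ring $\OO'$. It restricts to a fold valuation for $(K_i,M)$, with ring $\OO$. We have
\begin{equation}\label{f}
f=\nu\cdot\delta y=\nu\cdot(\delta x+\tau\delta\xi)+w\,\delta\tau,
\end{equation}
and $\delta a=\varphi(\gamma(a))+\sum\p_ba\,\delta y_b$ for $a\in K_i$. By Lemma~\ref{fold}(a) it follows that $w\delta(\OO)\subset\OO'$. So $\delta\colon MK_i\to M'K_i'$ is continuous.

Choose a transversal $P=\p/\p\tilde z_a$, and expand in $t=\tilde z_a-\theta_0$ as in Lemma~\ref{puiseux}. The element $\tau_j$ is algebraic over $MK_i$. It is not algebraic over $M'$, since otherwise $I_j\subset I(M')$, contrary to \eqref{minimal}. By Lemma~\ref{fold}(d), its minimal polynomial over $M'K_i'$ is not fixed by $\sigma$. We may therefore embed $M'K_i'(\tau_j)$ in the Puiseux field so that the expansion of $\tau_j$ contains a non-integer exponent. Let $a_rt^r$ be the first such term.

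The derivation $\delta$ commutes with $P$, so it acts by \eqref{termwise}. The coefficient of $t^{r-1}$ in $\delta\tau_j=0$ is $ra_r\,\delta t$. Hence $\delta t=0$. By \eqref{termwise} again, $\delta$ does not lower valuations, and so $\delta\tau\in\OO'$. Reducing \eqref{f} modulo $w$ and using \eqref{hamilton}, we obtain
\begin{equation}\label{residue}
f=\nu\cdot\frac{\p u}{\p\xi}-\tau\,\nu\cdot\frac{\p u}{\p x}
\end{equation}
in the residue field.

Here $f\neq0$, $\nu$ and $\tau$ belong to the residue field $\kappa$ of $K_i'(z)$, and the derivatives of $u$ belong to $M'$. The fields $\overline\kappa$ and $\overline{M'}$ are algebraically independent over $\overline{\kk(z)}$, and hence linearly disjoint over it. Apply to the coefficients in \eqref{residue} a $\overline{\kk(z)}$-linear functional on $\overline\kappa$ which sends $f$ to $1$. We find an $X\in\D$ with
\begin{equation}\label{Xu}
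Xu=1,\qquad Xz\in\overline{\kk(z)}^{\,2n}.
\end{equation}

\smallskip\noindent\emph{Step 3: grazing the $e$th mirror.}
Let $M''$ be the algebraic closure of $\kk(z)K'_{i+1}\cdots K'_{e-1}$. By \eqref{minimal} there is a fold valuation $v$ for $(K_e',M'')$, taken on the ray $z_{e-1}$. Since $u\neq0$ is the product of $\nu_e\cdot\xi_{e-1}$ and an element of $K_e'$, we have $v(u)=1$. Lemma~\ref{fold}(b) and (c) apply to $X$.

If $X$ is transversal, then $v(Xu)=-1$, contradicting \eqref{Xu}. Suppose that it is not. Write the completion as $C((\pi))$, with $\sigma$ fixing $C$ and $\sigma\pi=-\pi$. Elements fixed by $\sigma$ have even valuation. For $a\in C$, the element $Xa$ is fixed and $v(Xa)\geq-1$, so $v(Xa)\geq0$. Likewise $X(\pi^2)$ is fixed and has valuation at least $1$, hence at least $2$. Thus $X$ does not lower valuations, and $v(Xu)\geq1$. This again contradicts \eqref{Xu}.
\end{proof}

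\subsection{A common function}

\begin{lemma}\label{common}
The fields $A=\overline{K_i}$ and $B=\overline{K_j}$ have a common element $s\notin\kk$.
\end{lemma}

\begin{proof}
Suppose that $A\cap B=\kk$. Let $\U\supset AB$ be an algebraically closed field whose transcendence degree exceeds the cardinality of $AB$. The space $J=\U I_i=\U I_j$ is spanned by differential forms of $A$, and also by differential forms of $B$. So it is preserved by every automorphism of $\U$ over $A$ or over $B$.

Put $c_0=(y,\nu)$, and define $c_m$ for $m\geq1$ as follows. Let $V_m$ be the Zariski locus of $c_{m-1}$ over $A$ if $m$ is even, and over $B$ if $m$ is odd. Let $c_m$ be a generic point of $V_m$ over $\overline{AB}$. Then $c_m=g_mc_{m-1}$ for an automorphism $g_m$ of $\U$ over $A$, respectively $B$.

The irreducible varieties $V_m$ increase with $m$, so $V_m=V_{m+1}$ for some $m$. This variety is defined over both $A$ and $B$, hence over $\kk$. Therefore $\kk(c_m)$ and $AB$ are algebraically independent over $\kk$, and $\U\,d\kk(c_m)\cap J=0$. But the non-zero form $g_m\cdots g_1(\nu\cdot dy)$ lies in this intersection.
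\end{proof}

\subsection{Proof of Proposition~\ref{main}}
Adjoin $s$ to $K_i$ and to $K_j$. Since $s\notin\kk$, we can choose $s_1=s,s_2,\dots,s_{n-1}\in K_i$ such that $Dy=\sum e_bDs_b$ for all $D\in\D$, where the $e_b\in K_i^n$ form a basis of $\nu^\perp$. Put $p_b=\xi\cdot e_b$. By \eqref{alpha},
\[
d\alpha=\sum_b dp_b\wedge ds_b+\tfrac12\,d\tau\wedge dE\qquad\text{on }\D\times\D.
\]
This form is non-degenerate, so $(s_b,p_b,\tau,E)$ is a coordinate system. The derivation $H=\p/\p p_1$ is characterised by $d\alpha(H,D)=Ds$ for all $D\in\D$.

Make the same construction for the $j$th mirror point on $\tilde z$, obtaining coordinates $(\tilde s_b,\tilde p_b,\tau_j,E)$ with $\tilde s_1=s$. The $2$-form and the function $s$ are the same at both ends. Hence $H=\p/\p\tilde p_1$ as well, and
\begin{equation}\label{kills}
H\text{ kills }K_i,\ K_j,\ \tau,\ \tau_j,\ E,\ \tilde p_1-p_1,\text{ and }p_b,\tilde p_b\text{ for }b\geq2.
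\end{equation}

Take a fold valuation for $(K_i,M)$. Write $\xi=\xi^\parallel+w\nu/(\nu\cdot\nu)$. The vector $\xi^\parallel$ is $K_i$-linear in $p$, and
\[
w^2=(\nu\cdot\nu)(E-\xi^\parallel\cdot\xi^\parallel).
\]
Thus, for each coordinate derivation $D$ of $(s_b,p_b,\tau,E)$, the derivation $wD$ maps $K_i[\tau,\xi]$ into $\OO$. By the chain rule it maps $M$ into $\OO$ too. So all these derivations are moderate. Moreover $H(w^2)$ is a non-zero $K_i$-linear form in $p$, and hence a unit. So $H$ is transversal.

Apply Lemma~\ref{puiseux} to $H$ and $p_1$. By Lemma~\ref{algebraic}, the algebraic closure of $F=MK_iK_j$ embeds in the Puiseux field $\PP$. Denote the automorphism $t^r\mapsto e^{2\pi\sqrt{-1}\,r}t^r$ of $\PP$ by $\iota$. It fixes $\kk$ and commutes with the coordinate derivations of $(s_b,p_b,\tau,E)$. Therefore it maps paths to paths, and it preserves the hypersurface of each algebraic mirror point.

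The automorphism $\iota$ fixes $p_1$ and all elements listed in \eqref{kills}. Thus it fixes $w^2$. Since $w$ has order $1/2$ in $t$, we have $\iota w=-w$, that is,
\[
\iota z_i=z_{i-1}.
\]
In the same way $\iota z_{j-1}$ is either $z_{j-1}$ or $z_j$. Suppose that it is $z_{j-1}$. The entries of this ray lie in $M\subset\OO$, so they are then power series in $t$, and $Hz_{j-1}$ has no pole. The Jacobian $\p z_i/\p z_{j-1}$ has entries in $M$, so $Hz_i$ has no pole either. This is impossible, because $\nu\cdot H\xi=Hw$ has a pole. Hence $\iota z_{j-1}=z_j$.

The ring $\K\otimes_{\overline F}\PP$ is a differential domain. In the algebraic closure of its fraction field,
\[
z_0,\ \dots,\ z_{i-1}=\iota z_i,\ \iota z_{i+1},\ \dots,\ \iota z_{j-1}=z_j,\ \dots,\ z_q
\]
is the required path. \qed

\section{Isotropic rays \& proofs of the main results}\label{proofs}

It remains to treat paths with algebraic mirrors.

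\begin{lemma}\label{isotropic}
Suppose that every mirror point of a path lies on an irreducible hypersurface $\{G=0\}$ over $\kk$ whose leading form is coprime to $\xi\cdot\xi$. Then the path is not closed.
\end{lemma}

\begin{proof}
Let $F_m=\kk(z_0,\tau_1,\dots,\tau_m)$. We construct compatible valuations $v\colon F_m^*\to\mathbb Z$, trivial on $\kk$, with the following properties: $v(E)=1$, the ray $z_m$ is integral, and its residue has transcendence degree $2n-1$ over $\kk$. The residue of $z_m$ is then a generic point of a component of $\{E=0\}$. For $m=0$ take the valuation of an irreducible factor of the square-free polynomial $E$.

Suppose that $v$ is constructed on $F_m$. Write $z_m=(x,\xi)$, and let $G$ belong to the next mirror point $y=x+\tau\xi$. The leading coefficient of $G(x+\tau\xi)$, as a polynomial in $\tau$, is the leading form of $G$ evaluated at $\xi$. By hypothesis it is a unit. For any fixed direction at which this form is non-zero, a generic line meets the reduced hypersurface $\{G=0\}$ in distinct points. So the discriminant is a unit as well. Consequently any extension of $v$ to $F_{m+1}$ is unramified, $\tau$ is integral, and $\nabla G(y)\cdot\xi$ is a unit.

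The residue of $(y,\tau,\xi)$ has transcendence degree $2n-1$, and that of $(\tau,\xi)$ has at most $n$. So the residue of $y$ is a generic point of $\{G=0\}$. The polynomial $\nabla G\cdot\nabla G$ is not divisible by $G$, because $\nu\cdot\nu\neq0$. Its value at $y$ is therefore a unit.

By \eqref{refl}, $z_{m+1}$ is integral, and the residues of $(z_m,\tau)$ and $(z_{m+1},\tau)$ generate the same field. The residue of $\tau$ is algebraic over that of $z_{m+1}$, since $\nabla G(y)\cdot\xi_{m+1}=-\nabla G(y)\cdot\xi$ is a unit. This completes the induction.

If the path were closed, we would have $T\in F_q$ and $0=v(L^2)=2v(T)+1$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T2} and~\ref{T3}]
Let $\K$ be the algebraic closure of the fraction field of $\C[[z-z^0]]$, with the derivations $\p/\p z_a$. Its constants are $\C$. The Taylor series of the maps $z_m=(x_m,\xi_m)$ form a path, whose mirror points are the Taylor series of the vertices.

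Each vertex is a submersion into $\Gamma$ as a function of $z$. So a polynomial vanishes at a mirror point if and only if its restriction to $\Gamma$ is flat at the corresponding vertex. These polynomials form a prime ideal of height at most one, invariant under complex conjugation. Hence the algebraic mirror points correspond to the algebraic vertices, and the osculating polynomials are irreducible over $\C$.

Since $\Phi$ is flat at $z^0$, we have $z_q=(x-T\xi,\xi)$ for a power series $T$ with $T(z^0)|\xi^0|=L$. By \eqref{alpha} the form $\alpha_q-\alpha_0=-d(T^2E)/(2T)$ annihilates $\D$. Thus $T^2E=L^2$, and the path is closed.

Apply Proposition~\ref{main} until no transcendental mirror point is left. We obtain a closed path of signed length $L$ whose mirrors are given by osculating polynomials. Its entries are algebraic over $\C(z)$, so they define holomorphic functions on some open subset of $\C^{2n}$. This proves Theorem~\ref{T3}.

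A real form which is not divisible by $|x|^2$ is coprime to it over $\C$. If no vertex were circular, the last path would therefore contradict Lemma~\ref{isotropic}. This proves Theorem~\ref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The trajectories which touch $\p\Omega$ tangentially, or reflect infinitely often in finite time, form a null set~\cite[Section~1.3]{SV}. The remaining periodic points are covered by countably many open sets on which they are the zeros of a smooth map $\Phi$ of the form \eqref{Phi}.

The gradient of a smooth function vanishes almost everywhere on its zero set. By iteration, all derivatives of $\Phi$ vanish almost everywhere on $\{\Phi=0\}$. So almost every periodic point is absolutely periodic, and by Theorem~\ref{T2} its trajectory has a circular vertex. The vertex maps are submersions and the circular points form a null set. Hence the periodic points form a null set, and \eqref{weyl} follows from Ivrii's theorem.
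\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
In a ball the angle of incidence of a periodic trajectory is a rational multiple of $\pi$, so \eqref{weyl} also holds for $B$. Every point of a sphere is circular, so $\Omega$ is not a ball and $|\p\Omega|>|\p B|$. The claim follows by inverting \eqref{weyl} for $\Omega$ and for $B$.
\end{proof}

\appendix
\section{One-variable expansions}

\begin{lemma}\label{puiseux}
Let $F\supset\C$ have a discrete valuation, trivial on $\C$, with ring $\OO$ and uniformiser $w$. Let $P$ be a transversal derivation, and suppose that $P\theta=1$ for some $\theta\in\OO$. Let $C$ be the field of constants of $P$ in the completion $\widehat F$. Then
\[
\widehat F=C((\pi)),\qquad \theta=\theta_0+t,\qquad t=c\pi^2,
\]
for a uniformiser $\pi$ and some $\theta_0\in C$, $c\in C^*$. Hence the algebraic closure of $\widehat F$ embeds in the Puiseux field $\PP=\bigcup_N\overline C((t^{1/N}))$, and $P=d/dt$.

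If $D$ is a continuous derivation commuting with $P$, then $D(C)\subset C$ and $Dt\in C$, and on the algebraic closure of $\widehat F$
\begin{equation}\label{termwise}
D\sum_ra_rt^r=\sum_r(Da_r)t^r+Dt\sum_rra_rt^{r-1}.
\end{equation}
The same holds if $D$ takes values in a valued extension $F'$ which satisfies the hypotheses with the same $w,P,\theta$; in that case $D(C)$ and $Dt$ lie in the corresponding field $C'$.
\end{lemma}

Formula \eqref{termwise} extends such derivations to all of $\PP$. They commute with the automorphism of $\PP$ over $\overline C$ given by $t^r\mapsto e^{2\pi\sqrt{-1}\,r}t^r$. On $\widehat F$ this automorphism changes the sign of the uniformiser $\pi$. We call it the involution \emph{attached to} $P$ and $\theta$.

\begin{proof}
The derivation $P_0=(Pw)^{-1}P$ preserves the valuation ring, and $P_0w=1$. For integral $g$ the series $\sum_m(-w)^mP_0^mg/m!$ converges, is killed by $P_0$, and is congruent to $g$ modulo $w$. So $C$ maps isomorphically onto the residue field. Hence $\widehat F=C((w))$ and $P_0=d/dw$.

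Since $d\theta/dw=1/Pw$ has valuation one, we have $\theta=\theta_0+cw^2(1+O(w))$ with $c\neq0$. Taking the square root of the last factor gives $\pi$. The field $\PP$ is algebraically closed by the Newton--Puiseux theorem.

If $D$ commutes with $P$, then it maps constants of $P$ to constants of $P$, and $P(Dt)=D(1)=0$. So \eqref{termwise} holds on $\widehat F$ by continuity. Its right-hand side defines a derivation of $\PP$, and the formula extends to the algebraic closure of $\widehat F$ by uniqueness.
\end{proof}

\end{document}
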